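\documentclass{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=magenta]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand\ve{\varepsilon}
\newcommand\vf{\varphi}
\newcommand\cC{{\mathcal C}}
\newcommand\cF{{\mathcal F}}
\newcommand\cG{{\mathcal G}}
\newcommand\cM{{\mathcal M}}
\newcommand\cO{{\mathcal O}}
\newcommand\cS{{\mathcal S}}
\newcommand\cW{{\mathcal W}}
\newcommand\cZ{{\mathcal Z}}
\newcommand\bR{{\mathbb R}}
\newcommand\bZ{{\mathbb Z}}
\newcommand\ii{{\mathrm i}}

\begin{document}

\title[Linear response for singular SRB measures]{On linear response for singular SRB measures of piecewise affine hyperbolic maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

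\begin{abstract}
We study one-parameter families of piecewise affine hyperbolic maps of the plane. Under geometric assumptions, and with no smoothness of the SRB measure, we show that averages of smooth observables are absolutely continuous in the parameter. In particular, linear response holds at almost every parameter. This applies to Canestrari's perturbed cat map on the whole interval \(0<t<1\), and to every smooth curve of Lozi maps in the Misiurewicz set. ``Almost every'' cannot be replaced by ``every'': the response of the perturbed cat map is not Lipschitz at an explicit sequence of parameters.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

How do the statistics of a chaotic system react when the system is changed? Given maps \(\cF_t\) with SRB measures \(\mu_t\) and a smooth observable \(\vf\), one says that linear response holds at \(t\) if \(R(t)=\mu_t(\vf)\) is differentiable there. This is true for smooth hyperbolic attractors \cite{Rue97} and for some partially hyperbolic systems \cite{Dol04}. Singularities can destroy it. For piecewise expanding interval maps \(R\) need not be Lipschitz \cite{Bal07}, and in transversal families this failure is the rule \cite{LS18}.

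In dimension two one expects the stable direction to average out the effect of the singularities \cite{Rue18}, but the general theory of piecewise hyperbolic maps gives only H\"older continuity \cite{DL08}. Wormell \cite{Wor22b} asked whether Lozi maps have linear response in general. She reduced the convergence of the formal response series to a conjectural mixing property of the slice of the SRB measure on the singular line. In \cite{Wor22a} she derived a property of this kind for baker's maps from Fourier decay.

The closest result to ours is due to Canestrari \cite{Can24}, who proved linear response for discontinuous perturbations of a map \emph{with a smooth invariant density}, assuming uniform mixing of standard pairs. He then treated billiards with a small hole \cite{Can26}. In both papers the derivative is taken at the one conservative parameter, and the dissipative case is left open. Alves and Bahsoun \cite{AB26} allow singular measures, but for skew products whose base already has linear response.

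Here we remove the smoothness assumption for piecewise affine maps, at almost every parameter (Theorem \ref{thm:main}), and we show that it cannot be removed at every parameter. Mixing of standard pairs is deduced from geometric conditions. The example of \cite{Can24},
\begin{equation}\label{eq:cat}
 \cF_t(X,Y)=\bigl(\{X+Y\},\{X+(2-t)Y\}\bigr),
\end{equation}
illustrates both statements. It was shown there that \(R\) is differentiable at \(t=0\). For \(0<t<1\) the map contracts area, so \(\mu_t\) is singular. We prove the following.
\begin{itemize}
\item For every \(\vf\in\cC^2\), the function \(R\) is locally absolutely continuous on \((0,1)\), and the response formula holds at almost every \(t\) (Theorem \ref{thm:cat}).
\item At infinitely many parameters, the first being \(t_*=1-2\cos(3\pi/7)\), there is a smooth \(\vf\) with \(R(t)-R(t_*)\sim c\,(t-t_*)\bigl|\log|t-t_*|\bigr|\), \(c>0\) (Theorem \ref{thm:pisot}).
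\end{itemize}
For Lozi maps we answer Wormell's question positively at almost every point of every smooth curve in the Misiurewicz parameter set (Theorem \ref{thm:lozi}).

The mechanism is the following. The derivative of a finite time average contains integrals of \(\vf\circ\cF_t^n\) against slices of the measure on the singular lines. When the density is smooth, a slice is a standard pair, and it mixes. In our case it is a fractal measure, and it may fail to mix. However, as \(t\) varies, small clusters of the slice slide almost rigidly across the oscillations of \(\vf\circ\cF_t^n\). An average over \(t\) thus becomes a convolution, which is small if the Fourier transform of the slices decays.

Several tools are borrowed. Standard families, the growth lemma and the matching of nearby segments follow \cite{Che99,Can24}. Comparing parameter space with phase space is classical in dimension one, see \cite{Sch11,LS18}. For Fourier decay we use either the Erd\H os--Kahane argument \cite{PSS00}, or the distribution of the derivative cocycle as in \cite{ARW21,ARW23}. We control the latter by Dolgopyat's cancellations \cite{Dol98}, applied to complex standard pairs as in \cite{Esl17}. Fourier decay for SRB measures of analytic skew products is studied in \cite{LR26}.

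Our branches are affine and our observables are \(\cC^2\), whereas the abstract theorem of \cite{Can24} allows nonlinear branches and \(\cC^1\) observables. We do not prove the conditional mixing conjecture of \cite{Wor22b}, and we do not know whether the Lozi family has exceptional parameters.

Section \ref{sec:setting} contains the assumptions and the main theorem. Section \ref{sec:slices} collects estimates on orbits and slices. In Section \ref{sec:response} we deduce linear response from Fourier decay, and in Section \ref{sec:examples} we treat the examples. Section \ref{sec:coupling}, which uses only Section \ref{sec:slices}, proves mixing and Fourier decay.

We write \(m\) for Lebesgue measure in integrals, and \([A]_\eta\) for the \(\eta\)-neighborhood of \(A\). The constants \(C,c>0\) may change from line to line and are locally uniform in \(t\). The notation \(a\asymp b\) means \(cb\le a\le Cb\).

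\section{Setting and results}\label{sec:setting}

Let \(z=(x,y)\) be coordinates on \(\bR^2\). Fix \(\kappa_u,\kappa_s>0\) with \(\kappa_u\kappa_s<1\), and set
\[
 \mathscr C^u=\{|dy|\le\kappa_u|dx|\},\qquad \mathscr C^s=\{|dx|\le\kappa_s|dy|\}.
\]
A line or segment is \emph{unstable} or \emph{stable} if its direction lies in the corresponding cone. Lengths and integrals refer to \(dx\) on unstable segments and to \(dy\) on stable ones. Two unstable segments are \emph{\(\ve\)-close} if their endpoints and their slopes differ by at most \(\ve\).

For \(t\) in an interval \(P\), let \(\cS_t\) be a union of finitely many distinct stable lines. Let \(\mathcal J\) be the set of ways to choose a side of each line. Each \(j\in\mathcal J\) defines an open convex cell \(\cO_{j,t}\), possibly empty. On it we set \(\cF_t=F_{j,t}\), where \(F_{j,t}\) is an invertible affine map with linear part \(A_{j,t}\). The lines and the maps \(F_{j,t}\) are \(\cC^2\) in \(t\). The phase space \(\cM_t\) is a compact convex set with non-empty interior, continuous in \(t\), such that \(\cF_t(\cM_t\setminus\cS_t)\subset\cM_t\). We often omit \(t\).

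For a word \(w=w_0\dots w_{n-1}\) over \(\mathcal J\), let \(F_w=F_{w_{n-1}}\circ\dots\circ F_{w_0}\), with linear part \(A_w\). The \emph{cylinder} \(\cO_w\) is the open convex set of points whose itinerary begins with \(w\). An \emph{\(n\)-piece} of an unstable segment \(W\) is a subsegment of some \(F_w(W\cap\cO_w)\) with \(|w|=n\).

\begin{definition}
The family \(\{\cF_t\}\) is admissible if the following conditions hold locally in \(t\).
\begin{enumerate}
\item[(A1)] There is \(\lambda>1\) such that each \(A_j\) preserves \(\mathscr C^u\) and expands \(dx\) on it by at least \(\lambda\), and each \(A_j^{-1}\) preserves \(\mathscr C^s\) and expands \(dy\) on it by at least \(\lambda\).
\item[(A2)] Each \(F_j\) maps each line of \(\cS\) to an unstable line.
\item[(A3)] There are \(r_n,K_n>0\) with \(\liminf K_n\lambda^{-n}=0\) such that every disc of radius \(r_n\) meets at most \(K_n\) of the sets \(\cO_w\cap\cM\), \(|w|=n\), and at most \(K_n\) of the sets \(F_w(\cO_w\cap\cM)\).
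\item[(A4)] For each \(t\) there is an unstable segment \(W_*\) with the following property. For all \(\delta,\ve>0\) there is \(n\) such that every unstable segment \(W\subset\cM\) with \(|W|\ge\delta\) has an \(n\)-piece \(\ve\)-close to \(W_*\).
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:mixing}
Each map of an admissible family has an invariant probability measure \(\mu_t\) such that, for all unstable segments \(W\subset\cM_t\), all \(n\) and all Lipschitz \(\vf\),
\[
 \Bigl|\int_W\vf\circ\cF_t^n-|W|\,\mu_t(\vf)\Bigr|\le Ce^{-c\sqrt n}\|\vf\|_{\rm Lip}.
\]
\end{proposition}

Thus \(\mu_t\) attracts every absolutely continuous probability measure on \(\cM_t\). It is the SRB measure. We will also assume one of the following two conditions, for every \(t\).
\begin{enumerate}
\item[(N)] For every \(\ve>0\) there is \(n\) such that \(W_*\) has two non-parallel \(n\)-pieces \(\ve\)-close to \(W_*\). Moreover, \(W_*\) meets two cylinders \(\cO_e,\cO_{e'}\) with \(A_e^{-1}\mathscr C^s\cap A_{e'}^{-1}\mathscr C^s=\{0\}\).
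\item[(D)] All the \(A_{j,t}\) are equal to \(\operatorname{diag}(\Lambda(t),\sigma(t))\), and \(\sigma'(t)\ne0\). The map is injective on \(\operatorname{Int}\cM\setminus\cS\), and \(W_*\subset\operatorname{Int}\cM\).
\end{enumerate}
Let \(\vf_t(z)\) and \(h_t(z)\) be \(\cC^2\) in \((t,z)\in P\times\bR^2\), where \(h_t\) is any probability density supported in \(\cM_t\). Constants may depend on them. Set
\[
 R(t)=\mu_t(\vf_t),\qquad R_N(t)=\int(\vf_t\circ\cF_t^N)\,h_t\,dm .
\]

\begin{theorem}[Linear response]\label{thm:main}
Let \(\{\cF_t\}\) be admissible and satisfy {\rm(N)} or {\rm(D)}. Then \(R\in W^{1,p}_{\rm loc}(P)\) for every \(p<\infty\). For almost every \(t\), the function \(R\) is differentiable at \(t\) and
\begin{equation}\label{eq:formula}
 R'(t)=R_0'(t)+\sum_{N\ge0}\frac{d}{dt}\int\bigl(\vf_t\circ\cF_t^{N+1}-\vf_t\circ\cF_t^N\bigr)h_t\,dm .
\end{equation}
The series converges absolutely, almost everywhere and in \(L^p_{\rm loc}\).
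\end{theorem}

The statements are local. We therefore take \(P\) to be a small compact interval around a given parameter \(t_\circ\). The density at time \(k\) is
\[
 h_{t,k}=\sum_{|w|=k}|\det A_w|^{-1}(h_t\mathbf 1_{\cO_w})\circ F_w^{-1}.
\]
The quantity that replaces smoothness of the invariant density is
\[
 \Psi_t(L)=\sup\Bigl\{\Bigl|\int_Vh_{t,k}\,e^{\ii\xi y}dy\Bigr|:\ k\ge0,\ |\xi|\ge L,\ V\text{ a stable segment}\Bigr\}.
\]

\begin{proposition}\label{prop:fourier}
For an admissible family satisfying {\rm(N)} or {\rm(D)},
\begin{equation}\label{eq:F}
 \int_P\Psi_t(L)\,dt\le C\exp\bigl(-(\log L)^c\bigr),\qquad L\ge2.
\end{equation}
\end{proposition}

\begin{proposition}\label{prop:response}
For an admissible family satisfying \eqref{eq:F}, the function \(R_N\) is \(C(N+1)\)-Lipschitz and \(\|R_{N+1}'-R_N'\|_{L^1(P)}\le C\exp(-N^c)\).
\end{proposition}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:main}}]
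Interpolating between the two bounds of Proposition \ref{prop:response}, we get \(\sum_N\|R_{N+1}'-R_N'\|_{L^p}<\infty\). By Proposition \ref{prop:mixing}, \(R_N\to R\). Hence \(R_N\to R\) in \(W^{1,p}\), and all the claims follow.
\end{proof}

Let us comment on the assumptions. Condition (A2) plays the role of the transversality of future and past singularities in \cite{Can24}. Condition (A3) says that expansion beats cutting and overlapping, and (A4) is a form of topological mixing. Condition (N) says that neither the unstable nor the stable direction is locally constant. It puts no restriction on the way the family depends on \(t\). Condition (D) covers the opposite case of a constant derivative. No transversality to topological classes is required in either case.

\section{Orbits and slices}\label{sec:slices}

A \emph{\(w\)-orbit} is a sequence \(z_{j+1}=F_{w_j}z_j\), \(0\le j<n=|w|\), whether or not \(z_0\in\cO_w\). We parametrize it by \((x_n,y_0)\):
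\begin{equation}\label{eq:cross}
 x_0=\alpha_wx_n+s_wy_0+p_w,\qquad y_n=u_wx_n+\sigma_wy_0+d_w .
\end{equation}
By (A1), \(|u_w|\le\kappa_u\), \(|s_w|\le\kappa_s\) and \(C^{-n}\le|\alpha_w|,|\sigma_w|\le\lambda^{-n}\). We have \(\det A_w=\sigma_w/\alpha_w\). On a line of slope \(u\), the map \(F_w\) multiplies \(dx\) by \(\Lambda_w(u)=(1-s_wu)/\alpha_w\). For a concatenation \(vw\), with \(D=1-u_vs_w\asymp1\),
\begin{equation}\label{eq:concat}
\begin{aligned}
 \alpha_{vw}&=\frac{\alpha_v\alpha_w}D,& s_{vw}&=s_v+\frac{\alpha_v\sigma_vs_w}D,& p_{vw}&=p_v+\frac{\alpha_v(s_wd_v+p_w)}D,\\
 \sigma_{vw}&=\frac{\sigma_v\sigma_w}D,& u_{vw}&=u_w+\frac{\alpha_w\sigma_wu_v}D,& d_{vw}&=d_w+\frac{\sigma_w(u_vp_w+d_v)}D.
\end{aligned}
\end{equation}
Indeed, by \eqref{eq:cross} the point at time \(|v|\) of a \(vw\)-orbit of length \(n\) is
\begin{equation}\label{eq:middle}
 D^{-1}\bigl(\alpha_wx_n+s_w\sigma_vy_0+s_wd_v+p_w,\ \ u_v\alpha_wx_n+\sigma_vy_0+u_vp_w+d_v\bigr).
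\end{equation}

\begin{lemma}\label{lem:words}
The \(\cC^2(P)\) norms of \(u_w,s_w,p_w,d_w\) are at most \(C\), and those of \(\log|\alpha_w|\), \(\log|\sigma_w|\) are at most \(C|w|\). For \((x_n,y_0)\) in a bounded set, the points \(z_j\) of a \(w\)-orbit are uniformly \(\cC^2\) in \((t,x_n,y_0)\), and
\[
 |\partial_{x_n}z_j|\le C\lambda^{j-n},\qquad|\partial_{y_0}z_j|\le C\lambda^{-j}.
\]
\end{lemma}
\begin{proof}
If \(|w|\) is a large fixed number, the map \(u_v\mapsto u_{vw}\) has derivative at most \(1/2\) in modulus, and its coefficients are \(\cC^2\) in \(t\). Differentiating this recursion once, and then twice, we bound all the \(u_v\) in \(\cC^2\). The case of \(s_w\) is symmetric. The same argument then applies to \(d_w\) and \(p_w\). By \eqref{eq:concat}, the logarithms are sums of \(O(|w|)\) terms bounded in \(\cC^2\). The last claim follows from \eqref{eq:middle}.
\end{proof}

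A \emph{standard family} \(\cG\) is a finite collection of pairs \((W,\rho)\), where \(W\subset\cM\) is an unstable segment and \(\rho\in\mathbb C\) is a constant density. Set
\[
 \cG(\psi)=\sum\rho\int_W\psi,\qquad|\cG|=\sum|\rho||W|,\qquad\cZ(\cG)=\sum|\rho|.
\]
The family \(\cF^n\cG\) consists of the pairs \((F_w(W\cap\cO_w),\rho/|\Lambda_w(u)|)\) with \(|w|=n\), where \(u\) is the slope of \(W\). The mass of \(\cG\) within distance \(\eta\) of a stable line is at most \(C\eta\cZ(\cG)\).

\begin{lemma}[Growth]\label{lem:growth}
There are \(\theta<1\) and \(C_1\ge1\) such that \(\cZ(\cF^n\cG)\le C_1(\theta^n\cZ(\cG)+|\cG|)\).
\end{lemma}
\begin{proof}
Choose \(q\) with \(\theta^q:=K_q\lambda^{-q}<1\). A segment \(W\) meets at most \(K_q(1+C|W|)\) cylinders of length \(q\). Hence \(\cZ(\cF^q\cG)\le\theta^q\cZ(\cG)+C|\cG|\). Iterate, using that \(|\cG|\) is preserved.
\end{proof}

Points of \(W\) and \(W'\) are \emph{matched for \(n\) steps} if they lie in the same cylinder of length \(n\) and their \(n\)-th images have the same abscissa.

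\begin{lemma}[Matching]\label{lem:match}
Let \(W,W'\subset\cM\) be \(\ve\)-close. For every \(n\), the unmatched points have measure at most \(C\ve\), and the matching has Jacobian \(1+O(\ve)\). At time \(j\le n\), matched points and the slopes of their pieces differ by at most \(C\ve\lambda^{-j}\).
\end{lemma}
\begin{proof}
Let \(z_0\in W\cap\cO_w\). Let \(z_0'\) be the point on the line of \(W'\) whose \(w\)-orbit has the same \(x_n\). Then \(x_0'-x_0=s_w(y_0'-y_0)\), so \(|z_0'-z_0|\le C\ve\), and \(|z_j'-z_j|\le C\ve\lambda^{-j}\) by Lemma \ref{lem:words}. Thus \(z_0\) is matched unless it is within \(C\ve\) of an end of \(W\), or \(z_j\in[\cS]_{C\ve\lambda^{-j}}\) for some \(j\). By Lemma \ref{lem:growth}, the \(j\)-th event has measure at most \(C\ve\lambda^{-j}\). The Jacobian is \(\Lambda_w(u)/\Lambda_w(u')\), and slopes evolve like \(u_v\) in \eqref{eq:concat}.
\end{proof}

We now describe the slices of \(h_k=h_{t,k}\). A \emph{label} is a pair \(\omega=(y_0,w)\) with \(|w|=k\). Let \(V=\{x=sy+p\}\) be a stable line, with \(p\) bounded. There is a unique \(w\)-orbit with initial height \(y_0\) and \(z_k\in V\). Its final height is
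\[
 Y_\omega=\frac{u_wp+\sigma_wy_0+d_w}{1-u_ws}.
\]
The measure \(h_k\,dy\) on \(V\) is the image under \(Y\) of the measure on labels
\[
 d\nu_{t,k,V}=\frac{|\alpha_w|}{1-u_ws}\,(h_t\mathbf 1_{\cO_w})(z_0)\,dy_0 .
\]
Let \([v]\) be the set of labels whose word ends with \(v\). If \(V\) is a segment, we keep only the labels with \(z_k\in V\). With \(V_v=F_v^{-1}V\cap\cO_v\) and \(\xi_v=\xi\sigma_v/(1-u_vs)\), a change of variable gives
\begin{equation}\label{eq:scaling}
 \Bigl|\int_{[v]}e^{\ii\xi Y}d\nu_{t,k,V}\Bigr|=\frac{|\alpha_v|}{1-u_vs}\Bigl|\int_{V_v}h_{k-|v|}\,e^{\ii\xi_vy}dy\Bigr| .
\end{equation}
For \(0<r<1\), assign to each word of length \(k\) its shortest suffix \(v\) with \(|\sigma_v|\le r\), or the whole word if there is none. Let \(\cW_r\) be the set of words so obtained. The sets \([v]\), \(v\in\cW_r\), partition the labels. Each \(v\in\cW_r\) satisfies \(|\sigma_v|\ge cr\) and \(|v|\le C\log(2/r)\).

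\begin{lemma}\label{lem:slices}
There are \(\gamma,c_0\in(0,1/2)\) such that \(\nu=\nu_{t,k,V}\) has the following properties, uniformly in \(t,k,V\).
\begin{enumerate}
\item[(a)] \(\nu\{Y\in I\}\le C\min\{1,|I|^\gamma\}\) for every interval \(I\).
\item[(b)] \(\nu\{z_j\in[\cS]_\eta\}\le C\eta^c\) for each \(j<k\).
\item[(c)] If the coefficients of the lines \(V,V'\) differ by at most \(\eta\), then, in total variation, \(\|\nu_{t,k,V}-\nu_{t',k,V'}\|\le C\eta^c+C(k+1)|t-t'|^c\).
\item[(d)] \(\sum_{v\in\cW_r}\min\{\nu[v],\ve|\alpha_v|\}\le C\log(2/r)\,\ve^{2c_0}\) for all \(\ve>0\).
\end{enumerate}
\end{lemma}
\begin{proof}
We prove (a) and (b) with \(\mathbf 1_\cM\) in place of \(h\), which is stronger.

(a) The total mass is at most \(C\int\cZ(\cF^k\cG_{y_0})\,dy_0\le C\), where \(\cG_{y_0}\) is the horizontal chord of \(\cM\) at height \(y_0\), with density one. Let \(\Delta_k(r)\) be the supremum of \(\int_Vh_k\) over stable segments of length \(r\). By (A3) and \eqref{eq:scaling} with \(\xi=0\), there are \(q,C'\) such that \(\Delta_k(r)\le\frac12\Delta_{k-q}(C'r)\) for \(k\ge q\) and small \(r\). For \(k<q\) we have \(\Delta_k(r)\le Cr\). Choose \(\gamma\) with \(C'^\gamma\le2\) and argue by induction on \(k\).

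(b) Put \(n=k-j\). The restriction of \(\cF^j\cG_{y_0}\) to \([\cS]_\eta\) has \(\cZ\le C\) and mass at most \(C\eta\). By Lemma \ref{lem:growth}, our event has measure at most \(C(\theta^n+\eta)\). On the other hand, by (A2) the event forces \(z_k\) to lie within \(C^n\eta\) of one of \(C^n\) unstable lines. By (a), its measure is also at most \(C^n\eta^\gamma\). The smaller of the two bounds is at most \(C\eta^c\).

(c) For a fixed label, \(z_j\) moves by at most \(C(\lambda^{j-k}\eta+|t-t'|)\). Summing (b) over \(j\) controls the labels that enter or leave their cylinder. We may assume \(k|t-t'|\le1\). For the other labels, the density changes by at most \(C|\alpha_w|(\eta+(k+1)|t-t'|)\), and only if \(z_0\in\cM\) for one of the two choices of data. These labels are controlled by (a).

(d) Call \(v\) \emph{thick} if some orbit in \(\cM\) with itinerary \(v\) stays outside \([\cS]_\eta\) at times \(0,\dots,|v|-1\). By (b), the other words carry mass at most \(C\log(2/r)\eta^c\). If \(v\) is thick, then by Lemma \ref{lem:words} its cylinder contains a square of side \(c\eta\) in the coordinates \((x_{|v|},y_0)\). This set has area \(c\eta^2|\alpha_v|\) and lies in a fixed bounded region. So \(\sum|\alpha_v|\le C\eta^{-2}\) over the thick words of any given length. Take \(\eta=\ve^{1/3}\).
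\end{proof}

\section{Linear response}\label{sec:response}

This section proves Proposition \ref{prop:response}. A quantity is \emph{negligible} if it is \(O(\exp(-N^c))\) for some \(c>0\). This property survives taking positive powers and multiplying by powers of \(N\). On each horizontal chord, \(h(x,y)=\int\partial_xh(x',y)\mathbf 1_{\{x>x'\}}dx'\). So \(h\,dm\) is a superposition of segments with bounded total density, and Proposition \ref{prop:mixing} gives
\begin{equation}\label{eq:RN}
 |R_N-R|\le Ce^{-c\sqrt N}.
\end{equation}

Fix \(k<N\), a line \(S=\{x=sy+p\}\) of \(\cS\), and a side of \(S\). Put \(n=N-k\). For a label \(\omega=(y_0,w)\), we continue the orbit beyond \(z_k\in S\), regarding \(z_k\) as lying on the chosen side. Let \(v\) be its itinerary from time \(k\) to time \(N\). By (A2), \(|s-s_v|\ge c\) for every non-empty word \(v\). By \eqref{eq:cross},
\begin{equation}\label{eq:xN}
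 x_N=\frac{s-s_v}{\alpha_v}\,(Y_\omega-q_v),\qquad q_v=\frac{p_v-p}{s-s_v}.
\end{equation}
The functions \(Y_\omega\) and \(q_v\) are bounded in \(\cC^2(P)\). If \(v\) begins with a non-empty word \(\bar v\), then \eqref{eq:concat} gives
\begin{equation}\label{eq:qv}
 |s_v-s_{\bar v}|+|q_v'-q_{\bar v}'|\le C|\bar v|\,|\alpha_{\bar v}| .
\end{equation}
By (A2) and Lemma \ref{lem:slices}(a), for \(\ell\ge1\),
\begin{equation}\label{eq:future}
 \nu_{t,k,S}\{z_{k+j}\in[\cS]_\eta\text{ for some }0\le j\le\ell\}\le C^\ell\eta^\gamma .
\end{equation}
Here and below, the line \(S\) itself is disregarded at time \(k\).

Let \(x_N'\) be the derivative of \eqref{eq:xN} at fixed \((\omega,v)\). Define
\[
 T[\vf](t)=\int J_{\omega,v}\,\vf_t(z_N)\,d\nu_{t,k,S}(\omega),\qquad J_{\omega,v}=\pm\frac{1-u_ws}{1-u_ws_v}\,\alpha_vx_N',
\]
with the sign \(+\) for the left side. Since \(x_N\) is bounded along orbits in \(\cM\),
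\begin{equation}\label{eq:J}
 J_{\omega,v}=B_{\omega,v}\,(Y_\omega'-q_v')+O(n\lambda^{-n}),\qquad B_{\omega,v}=\pm(s-s_v)\frac{1-u_ws}{1-u_ws_v}.
\end{equation}

\begin{lemma}\label{lem:derivative}
We have \(R_N'=U[\vf]+\sum T[\vf]\), where the sum is over \(k<N\), the lines \(S\) and their sides, and
\[
 U[\vf]=\sum_{|w|=N}\iint_{\{z_0\in\cO_w\}}\partial_t\bigl[|\alpha_w|\,h_t(z_0)\vf_t(z_N)\bigr]dx_N\,dy_0 .
\]
Moreover, \(|T[\vf]|\le C\), \(|U[\vf]|\le C(N+1)\), and \(R_N\) is \(C(N+1)\)-Lipschitz.
\end{lemma}
\begin{proof}
On each cylinder use the variables \((x_N,y_0)\), so that \(dm=|\alpha_w|\,dx_Ndy_0\). For fixed \(y_0\), the cylinder is defined by finitely many inequalities on \(x_N\), one for each pair \((k,S)\), with thresholds \eqref{eq:xN}. The thresholds are \(\cC^2\) in \(t\), so \(R_N\) is Lipschitz. By (A2), for each \(t\) they are distinct for all but finitely many \(y_0\). Differentiating the integrand gives \(U\). Differentiating the endpoints gives the terms \(T\), by the formula for \(\alpha_{wv}\) in \eqref{eq:concat}. The bounds follow from \eqref{eq:J} and Lemmas \ref{lem:words} and \ref{lem:slices}(a).
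\end{proof}

The terms with small \(n\) vary slowly with \(t\).

\begin{lemma}\label{lem:slow}
On intervals of length at most \(\exp(-N^{2/5})\), the functions \(R\), \(U[\vf]\), and \(T[\vf]\) for \(n\le N^{1/3}\), have negligible oscillation.
\end{lemma}
\begin{proof}
Let \(\delta=|t-t'|\). For \(R\), use \eqref{eq:RN} and Lemma \ref{lem:derivative}. In \(U\), the orbit with given \((w,x_N,y_0)\) moves by at most \(C\delta\). The orbits that enter or leave their cylinder have mass at most \(CN\delta\), by Lemma \ref{lem:growth}. For the others, the integrand changes by at most \(CN^2|\alpha_w|\delta\). In \(T\), Lemma \ref{lem:slices}(c) lets us replace the two measures by their minimum. By \eqref{eq:future}, the word \(v\) is the same at \(t\) and \(t'\) outside a set of measure \(C^n\delta^\gamma\). For fixed \((\omega,v)\), the integrand changes by at most \(C^n\delta\).
\end{proof}

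The next lemma is the core of the paper.

\begin{lemma}\label{lem:fast}
If \(n>N^{1/3}\), then \(\bar T=T[\vf]-R\,T[1]\) is negligible in \(L^1(P)\).
\end{lemma}
\begin{proof}
Fix constants \(1\gg c_1\gg c_2>0\), and set
\[
 \delta=\exp(-N^{1/7}),\qquad\ell=\lfloor c_1\log(1/\delta)\rfloor,\qquad L=\delta^{-c_2},
\]
\[
 \eta=\Bigl(L^{-1}+\int_P\Psi_t(\sqrt L)\,dt\Bigr)^{c_0}.
\]
By \eqref{eq:F}, \(\eta\) is negligible. Also \(\eta\ge1/L\). Cut \(P\) into intervals \(Q\) of length between \(\delta/2\) and \(\delta\). In each \(Q\) choose \(t_0\) at which \(\Psi_t(\sqrt L)\) does not exceed its mean over \(Q\). By Jensen's inequality, it suffices to prove that
\begin{equation}\label{eq:goal}
 \frac1\delta\int_Q|\bar T|\,dt\le\frac{CN^2}\eta\bigl(L^{-1}+\Psi_{t_0}(\sqrt L)\bigr)^{2c_0}+\text{negligible}.
\end{equation}
Write \(\nu=\nu_{t_0,k,S}\). By Lemma \ref{lem:slices}(c), \(\|\nu_{t,k,S}-\nu\|\) is negligible for \(t\in Q\). We may assume that \(S\) meets the interior of \(\cM\) at \(t_0\), since otherwise \(\nu=0\).

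\smallskip\noindent\emph{Step 1: freezing the weights.}
Call a label \emph{regular} if, at \(t_0\), the following hold: \(z_0\in\cO_w\cap\cM\); the points \(z_0,\dots,z_{k+\ell}\) lie outside \([\cS]_{\sqrt\delta}\); and \(z_k\) is at distance at least \(\sqrt\delta\) from the ends of \(S\cap\cM\). By Lemma \ref{lem:slices} and \eqref{eq:future}, the other labels have negligible measure. For a regular label and \(t\in Q\), these points move by at most \(C^\ell\delta\ll\sqrt\delta\). So the first \(\ell\) symbols \(\bar v\) of \(v\) do not depend on \(t\). Put
\[
 b_\omega=(Y_\omega'-q_{\bar v}')(t_0),\qquad J_\omega=B_{\omega,\bar v}(t_0)\operatorname{sgn}(b_\omega)\max\{|b_\omega|-2\eta,0\}.
\]
By \eqref{eq:qv}, for every word \(v\) beginning with \(\bar v\),
\begin{equation}\label{eq:speed}
 Y_\omega'-q_v'=b_\omega+O(L^{-2})\quad\text{on }Q .
\end{equation}
Hence \(J_{\omega,v}=J_\omega+O(\eta)\) along orbits in \(\cM_t\). Call a regular label \emph{moving} if \(|b_\omega|\ge\eta\). For the other regular labels, \(J_\omega=0\).

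\smallskip\noindent\emph{Step 2: from parameters to points.}
Let \(G_t\) be the set of moving labels for which, at the parameter \(t\), we have \(z_k\in\cM_t\) and \(z_k,\dots,z_{N-1}\notin[\cS_t]_{L^3\delta}\). For \(\omega\in G_t\) with itinerary \(v\), define
\[
 \psi_\omega(t)=Y_\omega(t)-q_v(t)+q_v(t_0).
\]
This number lies in an interval \(I_\omega\) of length \(C\delta\) centered at \(Y_\omega(t_0)\). At the parameter \(t_0\), consider the \(v\)-orbit of the point of \(S\) with height \(\psi_\omega(t)\). By \eqref{eq:xN}, its final abscissa is \((1+O(N\delta))x_N\). By Lemma \ref{lem:words}, it stays within \(CN\delta\ll L^3\delta\) of \(z_k,\dots,z_N\). So it is a true orbit of \(\cF_{t_0}\), with itinerary \(v\).

It follows that \(\psi_\omega(t)\) determines \(v\). By \eqref{eq:speed}, it then determines \(t\), and for \(H\ge0\)
\begin{equation}\label{eq:transfer}
 \int_{\{t\in Q:\,\omega\in G_t\}}H(\psi_\omega(t))\,dt\le\frac2\eta\int_{I_\omega}H(y)\,dy .
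\end{equation}

Let \(E_t\) consist of the irregular labels and of the moving labels outside \(G_t\). We claim that \(\delta^{-1}\int_Q\nu(E_t)\,dt\) is negligible. The labels with \(z_k\notin\cM_t\) are \(\nu_{t,k,S}\)-null, so their \(\nu\)-measure is negligible. Next, fix a moving label. Consider the parameters for which \(z_k\in\cM_t\) and the orbit first enters \([\cS_t]_{L^3\delta}\) at time \(k+j\). Necessarily \(j>\ell\). The construction above, with \(j\) in place of \(n\), sends these parameters to points of \(I_\omega\) whose \(j\)-th image lies in \([\cS_{t_0}]_{2L^3\delta}\). By (A2) and Lemma \ref{lem:growth}, such points have measure at most \(CL^3\delta(\theta^j+\delta)\). By \eqref{eq:transfer}, the proportion of \(Q\) that is lost is at most \(CNL^4(\theta^\ell+\delta)\). This is negligible because \(c_2\ll c_1\), and the claim is proved.

Let \(\Phi(y)\) be the value of \(\vf_{t_0}\circ\cF_{t_0}^n-R(t_0)\) at the point of \(S\cap\cM\) with height \(y\), on the chosen side. Extend \(\Phi\) by zero. We have shown that, up to an error with negligible mean over \(Q\),
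\begin{equation}\label{eq:frozen}
 \bar T(t)=\int_{G_t}J_\omega\,\Phi(\psi_\omega(t))\,d\nu(\omega).
\end{equation}

\smallskip\noindent\emph{Step 3: frequencies.}
Let \(\chi\) be a Schwartz function whose Fourier transform equals one on \([-1,1]\) and vanishes outside \([-2,2]\). Set \(\chi_i(y)=2^i\chi(2^iy)\). By (A2) and Proposition \ref{prop:mixing}, the integral of \(\Phi\) over any interval is \(O(\exp(-cN^{1/6}))\). So \(\Phi*\chi_{i_0}\) is uniformly negligible when \(2^{i_0}\asymp\delta^{-2}\). The variation of \(\Phi\) is at most \(C^N\). So \(\|\Phi-\Phi*\chi_{i_1}\|_{L^1}\le e^{-N}\) for some \(i_1\asymp N\), and this part contributes negligibly by \eqref{eq:transfer}.

It remains to estimate \eqref{eq:frozen} with \(\Phi\) replaced by each of the \(O(N)\) functions \(\Phi_i=\Phi*(\chi_{i+1}-\chi_i)\), \(i_0\le i<i_1\). Each \(\Phi_i\) is bounded, is \(C2^i\)-Lipschitz, and has frequencies \(|\xi|\asymp2^i\). Fix \(i\) and put \(r=L2^{-i}\le CL\delta^2\).

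\smallskip\noindent\emph{Step 4: clusters move rigidly.}
We partition the labels into \emph{clusters}, using \(\cW_r\) at the parameter \(t_0\). If \(f\in\cW_r\) and \(|\sigma_f|\le r\), then \([f]\) is one cluster. Otherwise \(|f|=k\), and we subdivide \([f]\) by cutting the \(y_0\)-axis into intervals of length \(r/|\sigma_f|\).

Let \(\omega,\omega'\) be regular labels in one cluster. Then \(Y_{\omega'}-Y_\omega\) equals \(\sigma_f/(1-u_fs)\) times the difference of their heights at time \(k-|f|\). By Lemma \ref{lem:words}, on \(Q\),
\begin{equation}\label{eq:cluster}
 |Y_{\omega'}-Y_\omega|\le Cr,\qquad|Y_{\omega'}'-Y_\omega'|\le CNr .
\end{equation}
Since \(C^\ell r\ll\sqrt\delta\), the two labels have the same \(\bar v\). Therefore \(|b_{\omega'}-b_\omega|+|J_{\omega'}-J_\omega|\le CNr\). We claim that, if both labels are in \(G_t\),
\begin{equation}\label{eq:rigid}
 \psi_{\omega'}(t)=\psi_\omega(t)+Y_{\omega'}(t_0)-Y_\omega(t_0)+O(NrL^{-3}).
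\end{equation}
If their itineraries \(v,\tilde v\) agree, this follows from \eqref{eq:cluster}. Otherwise let \(g\) be their longest common prefix. At time \(k+|g|\) the two orbits are separated by a singular line, so their distance is at least \(L^3\delta\). It is also at most \(Cr/|\alpha_g|\). Thus \(|\alpha_g|\le Cr/(L^3\delta)\). By \eqref{eq:qv}, \(q_v-q_{\tilde v}\) varies by at most \(CNrL^{-3}\) on \(Q\). This proves \eqref{eq:rigid}.

For a cluster \(\Gamma\) and \(\omega\in\Gamma\), set
\[
 H_\omega(y)=\Bigl|\int_\Gamma\Phi_i\bigl(y+Y_{\omega'}(t_0)-Y_\omega(t_0)\bigr)d\nu(\omega')\Bigr| .
\]
We may discard the clusters in which \(J_\omega=0\) for every regular label. In the others, all regular labels are moving, so \(\Gamma\setminus G_t\subset E_t\). By \eqref{eq:rigid}, for every \(\omega\in\Gamma\cap G_t\),
\[
 \Bigl|\int_{\Gamma\cap G_t}J_{\omega'}\Phi_i(\psi_{\omega'}(t))\,d\nu(\omega')\Bigr|\le CH_\omega(\psi_\omega(t))+C\nu(\Gamma\cap E_t)+\frac{CN}{L^2}\nu(\Gamma).
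\]
The left side is also at most \(C\nu(\Gamma)\). Average over \(\omega\in\Gamma\), using this trivial bound when \(\omega\notin G_t\). Then integrate in \(t\), using \eqref{eq:transfer}. Up to negligible terms, the contribution of \(\Phi_i\) to \eqref{eq:goal} is at most
\begin{equation}\label{eq:conv}
 \frac C\eta\sum_\Gamma\ \sup_{\omega\in\Gamma\text{ regular}}\ \frac1\delta\int_{I_\omega}H_\omega(y)\,dy .
\end{equation}

\smallskip\noindent\emph{Step 5: Plancherel.}
Multiply \(\Phi_i\) by a Schwartz window at scale \(\delta\) which has modulus at least one on \(I_\omega\) and frequencies in \([-1/\delta,1/\delta]\). The product has \(L^2\) norm \(O(\sqrt\delta)\) and frequencies \(|\xi|\asymp2^i\). Moving the window inside the integral defining \(H_\omega\) costs \(O(\nu(\Gamma)r/\delta)\). By the Cauchy--Schwarz inequality and Plancherel's theorem,
\[
 \frac1\delta\int_{I_\omega}H_\omega\le C\widehat\Gamma+C\nu(\Gamma)\frac r\delta,\qquad\widehat\Gamma:=\sup_{|\xi|\asymp2^i}\Bigl|\int_\Gamma e^{\ii\xi Y(t_0)}d\nu\Bigr| .
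\]
If \(\Gamma=[f]\) with \(|\sigma_f|\le r\), then \(|\xi_f|\ge cL\), and \eqref{eq:scaling} gives \(\widehat\Gamma\le C|\alpha_f|\Psi_{t_0}(\sqrt L)\). If \(|\sigma_f|>r\), then \([f]\) contains at most \(C|\sigma_f|/r\) clusters of positive mass. An integration by parts in \(y_0\) gives \(\widehat\Gamma\le C|\alpha_f|2^{-i}/|\sigma_f|\) for each, so their sum is at most \(C|\alpha_f|/L\). Since also \(\widehat\Gamma\le\nu(\Gamma)\), Lemma \ref{lem:slices}(d) yields
\[
 \sum_\Gamma\widehat\Gamma\le CN\bigl(L^{-1}+\Psi_{t_0}(\sqrt L)\bigr)^{2c_0}.
\]
Inserting this in \eqref{eq:conv} and summing over \(i\), we obtain \eqref{eq:goal}.
\end{proof}

\begin{proof}[\textbf{Proof of Proposition \ref{prop:response}}]
Lemma \ref{lem:derivative} for the observable \(1\) gives \(U[1]+\sum T[1]=0\). Hence
\[
 R_N'=U[\vf]-R\,U[1]+\sum\bigl(T[\vf]-R\,T[1]\bigr).
\]
Cut \(P\) into intervals \(Q\) of length comparable to, and at most, \(\exp(-(N+1)^{2/5})\). By Lemmas \ref{lem:slow} and \ref{lem:fast}, \(R_{N+1}'-R_N'=f_1+f_2\), where \(f_1\) has negligible oscillation on each \(Q\) and \(f_2\) is negligible in \(L^1(P)\). We have
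\[
 \int_Q|f_1+f_2|\le\Bigl|\int_Q(R_{N+1}'-R_N')\Bigr|+|Q|\operatorname{osc}_Qf_1+2\int_Q|f_2| .
\]
The first term is \(O(e^{-c\sqrt N})\) by \eqref{eq:RN}. So the sum over \(Q\) is negligible.
\end{proof}

\section{The perturbed cat map and the Lozi maps}\label{sec:examples}

\subsection{The perturbed cat map}
Consider \eqref{eq:cat} on the unit square, for \(0<t<1\). It has four branches with the same linear part. The singular lines are \(X+Y=1\) and \(X+(2-t)Y\in\{1,2\}\). Let \(g=g(t)\in(1,\frac{1+\sqrt5}2)\) solve \(g^2-(1-t)g-1=0\), and note that \(g'<0\). In the coordinates \(x=X+gY\), \(y=gX-Y\), the linear part is diagonal, with
\[
 \Lambda=1+g>2,\qquad\sigma=1-1/g,\qquad\Lambda\sigma=1-t .
\]

\begin{theorem}\label{thm:cat}
For \(t\in(0,1)\), the family \eqref{eq:cat} is admissible and satisfies {\rm(D)}. Hence, for every \(\vf\in\cC^2([0,1]^2)\), the function \(\mu_t(\vf)\) belongs to \(W^{1,p}_{\rm loc}(0,1)\) for all \(p<\infty\), and \eqref{eq:formula} holds almost everywhere.
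\end{theorem}
\begin{proof}
The singular lines are mapped to lines parallel to the sides of the square, whose slopes \(dy/dx\) are \(g\) and \(-1/g\). So the singular lines have \(|dx/dy|\le(g-1)/(g+1)<1/4\). Thus (A1) and (A2) hold with \(\kappa_u=2\), \(\kappa_s=1/4\) and some \(\lambda>2\). The difference of the two coordinates of the image is \((1-t)Y\) modulo one, so the map is injective on the open square.

On the annulus \((\bR/\bZ)\times(0,1)\), the map is locally affine except where the image crosses the circle \(Y\in\bZ\). A small convex set is therefore split into at most two convex parts at each step, forward or backward. After \(n\) steps there are \(O(2^n)\) parts. In each of them the itinerary changes only across \(O(n)\) lines, which correspond to \(X\in\bZ\). This gives (A3) with \(K_n=Cn^22^n\).

We turn to (A4). The point \(O=(t,1)\) is fixed by one branch. In the annulus, let \(\Sigma\) and \(\Upsilon\) be the stable and unstable rays issuing from \(O\). The ray \(\Sigma\) has negative slope in \((X,Y)\), winds \(g>1\) times around the annulus, and is contracted to \(O\). After a few steps, any unstable segment has positive slope, and its \(Y\)-extent is expanded by a factor bounded away from \(2\) from above. Keeping the longer part after each cut, we eventually get a segment joining the two boundary circles, and this must cross \(\Sigma\). So every unstable segment \(W\) has an interior point that falls into \(\Sigma\) under the annulus map.

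We claim that such a point can be chosen with orbit disjoint from \(\cS\). Following the points of \(W\) just below the one we found, we obtain \(n\)-pieces converging to a short initial part \(\Upsilon_0\) of \(\Upsilon\). Their distance from \(\Upsilon_0\) is comparable to \(\sigma^n\), so it is not zero. Now \(\Upsilon_0\) also has an interior point \(z\) falling into \(\Sigma\). The orbit of \(z\) meets \(\cS\) finitely many times, at points where the annulus map is smooth, and \(\cS\) is transversal to the contracting eigendirection. Hence, for large \(n\), the intersection of the \(n\)-piece with the contracting eigenline through \(z\) has the required property.

It follows that \(W\), and every segment near it, has a piece crossing \(\Sigma\) close to \(O\). Their later pieces converge uniformly to a fixed closed segment \(W_*\subset\Upsilon_0\setminus\{O\}\). Compactness of the set of unstable segments of length at least \(\delta\) gives (A4). Finally \(\sigma'\ne0\), so (D) holds. The dependence of the coordinates on \(t\) is absorbed into \(\vf_t\) and \(h_t\).
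\end{proof}

The exceptional set in Theorem \ref{thm:cat} is not empty.

\begin{theorem}[Failure of linear response]\label{thm:pisot}
Let \(p\ge2\) be an integer, let \(\beta>2\) solve \(\beta^p(\beta-2)=\beta-1\), and let \(t_*=1-\beta^{1-p}\). There is \(\vf\in\cC^\infty\) such that, for the family \eqref{eq:cat},
\[
 \lim_{t\to t_*}\frac{\mu_t(\vf)-\mu_{t_*}(\vf)}{(t-t_*)\bigl|\log|t-t_*|\bigr|}=\frac{|\Lambda'(t_*)|}{\beta\log\beta}\,\mu_{t_*}(\vf)>0 .
\]
\end{theorem}
\begin{proof}
At \(t_*\) we have \(\Lambda=\beta\) and \(\sigma=\beta^{-p}\). On the unit circle \(|\zeta^p(\zeta-2)|>|\zeta-1|\). By Rouch\'e's theorem, the other conjugates of \(\beta\) lie in the open unit disc. Moreover \(\beta\) is an algebraic unit, so \(g\) and \(1/g=1-\sigma\) belong to \(\bZ[\beta]\). The branches are \((x,y)\mapsto(\beta x+e_j,\beta^{-p}y+d_j)\), and the sides of the square lie on lines \(x=\kappa y+\kappa'\), with \(e_j,d_j,\kappa,\kappa'\in\bZ[\beta]\).

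\smallskip\noindent\emph{Step 1: the singular orbits are confined.}
Let \(K\) be the set of all sums \(\sum_{i\ge0}\beta^{-pi}d_{j_i}\). It is compact, and it has measure zero because \(4<\beta^p\). Consider any \(w\)-orbit that starts on one of the four side lines with \(y_0\in K\) and has \(|x_n|\le10\). Then
\[
 x_n=\pi_n+\kappa\sum_{pi>n}\beta^{n-pi}d_{j_i},
\]
where \(\pi_n\) is a polynomial in \(\beta\) with coefficients in a fixed finite subset of \(\bZ[\beta]\). The algebraic integer \(\pi_n\) and all its conjugates are bounded, so it takes finitely many values (compare \cite{Gar62}). Hence \(x_n\) lies in a fixed finite union \(E\) of affine copies of \(K\). The \(x\)-marginal of \(\mu_{t_*}\) has bounded density, by Lemma \ref{lem:growth}. So there is a smooth \(f\ge0\), with compact support disjoint from \(E\), such that \(\vf=f(X+g(t_*)Y)\) has \(\mu_{t_*}(\vf)>0\).

Put \(\ve=|t-t_*|\) and \(n_0=\log(1/\ve)/\log\beta\). Fix a small \(\tau>0\) and let \(n=\lfloor(1-\tau)n_0\rfloor\). The measure \(\mu_t\) is the limit of the iterates of a normalized segment in the expanding eigendirection of \(\cF_t\). These families have bounded \(\cZ\), and at late times their segments \(W\) have heights within \(C\ve\) of \(K\). Since \(\mu_t\) gives no mass to stable lines, the estimates below for such \(W\) pass to \(\mu_t\).

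\smallskip\noindent\emph{Step 2: times up to \(n\).}
Let \(r\) lie between \(t_*\) and \(t\), and put \(\vf_r=f(X+g(r)Y)\). The arclength integral of \(\vf_r\circ\cF_r^n\) over \(W\) equals
\[
 c_W(r)\,\Lambda(r)^{-n}\sum_{|w|=n}\int_{I_w(r)}f(x)\,dx .
\]
Here \(c_W\asymp1\) is uniformly smooth, and \(I_w(r)\) is the projection of \(F_{w,r}(W\cap\cO_{w,r})\). Apart from the images of the two ends of \(W\), each endpoint of an \(I_w(r)\) comes from a point on a side of the square with height within \(C\ve\) of \(K\). By Step 1, it lies within \(C\ve\beta^n=o(1)\) of \(E\), where \(f\) vanishes. The two remaining endpoints move with speed \(O(\beta^n)\). So the sum, which is Lipschitz in \(r\), has derivative \(O(\beta^n)\). We conclude that
\begin{equation}\label{eq:head}
 \mu_t(\vf)=\bigl(\beta/\Lambda(t)\bigr)^n\mu_t(\vf\circ\cF_{t_*}^n)+O(\ve).
\end{equation}

\smallskip\noindent\emph{Step 3: later times.}
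Let \(\psi_j=\vf\circ\cF_{t_*}^j-\mu_{t_*}(\vf)\) and \(a_j=\mu_t(\psi_j)\). By Proposition \ref{prop:mixing}, \(a_j=o(\ve)\) for \(j\ge n_0^3\). By invariance,
\[
 a_j-a_{j+1}=\mu_t(\psi_j\circ\cF_t-\psi_j\circ\cF_{t_*}).
\]
Work in the coordinates of \(t_*\). The difference between the push-forwards of \(W\) under \(\cF_t\) and \(\cF_{t_*}\) consists of boundedly many terms of three kinds: segments of length \(O(\ve)\), segments of density \(O(\ve)\), and pairs of \(C\ve\)-close segments with opposite densities. By Lemma \ref{lem:match}, \(|a_j-a_{j+1}|\le C\ve\) for all \(j\).

Now let \(j\ge(1+3\tau)n_0\), and match the pairs for \(\lfloor\tau n_0\rfloor\) steps. The matched parts still have opposite densities and are \(C\ve^{1+c\tau}\)-close. By Lemma \ref{lem:match}, they contribute \(O(\ve^{1+c\tau})\). Everything else forms a family with mass \(O(\ve)\) and \(\cZ\le C\).

The singular lines of \(\cF_{t_*}^q\) have at most \(2q\) directions, so a small disc meets at most \(4q\) cylinders. For this single map, Lemma \ref{lem:growth} therefore holds with any \(\theta>1/\beta\). After \(\lfloor(1+\tau)n_0\rfloor\) more steps our family has \(\cZ\le C_\tau\ve\). By Proposition \ref{prop:mixing}, it contributes at most \(C_\tau\ve e^{-c\sqrt{\tau n_0}}\). Summing over \(n\le j\le n_0^3\), we get \(|a_n|\le C\tau\ve n_0+o(\ve)\).

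Insert this in \eqref{eq:head}, divide by \((t-t_*)|\log\ve|\), and let first \(t\to t_*\) and then \(\tau\to0\).
\end{proof}

\subsection{The Lozi maps}
After rescaling the second coordinate, the Lozi map is \(\cF_{a,b}(x,y)=(1-a|x|+by,\ x)\). The Misiurewicz set is
\[
 \mathcal U=\Bigl\{(a,b):\ b>0,\ \ a\sqrt2>b+2,\ \ 2a+b<4,\ \ b<\frac{a^2-1}{2a+1}\Bigr\}.
\]
Let \(\sigma>0\) and \(-\Lambda<0\) be the eigenvalues of the right branch, so that \(a=\Lambda-\sigma\) and \(b=\Lambda\sigma\). Put \(Z=(1/(1-\sigma),0)\). Misiurewicz \cite{Mis80} proved that, for \((a,b)\in\mathcal U\), the triangle \(\cM\) with vertices \(Z,\cF Z,\cF^2Z\) satisfies \(\cF\cM\subset\cM\).

\begin{theorem}\label{thm:lozi}
Every \(\cC^2\) curve in \(\mathcal U\) defines an admissible family satisfying {\rm(N)}, so Theorem \ref{thm:main} applies to it. Moreover, for \(\vf\in\cC^2\), the function \((a,b)\mapsto\mu_{a,b}(\vf)\) belongs to \(W^{1,p}_{\rm loc}(\mathcal U)\) for all \(p<\infty\), and it is differentiable almost everywhere.
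\end{theorem}
\begin{proof}
In \(\mathcal U\) we have \(b<1/2\) and \(\Lambda<2\). Locally we can choose \(\lambda>\sqrt2\) with \(\lambda+b/\lambda<a\). The branches act on slopes \(u=dy/dx\), and their inverses act on \(s=dx/dy\), by
\begin{equation}\label{eq:mobius}
 u\mapsto\frac1{bu\mp a},\qquad s\mapsto\frac b{s\pm a}.
\end{equation}
So (A1) holds with \(\kappa_u=1/\lambda\) and \(\kappa_s=1/2\). The line \(\cS=\{x=0\}\) is mapped to \(\{y=0\}\), which gives (A2).

The right branch multiplies the function \(G=x-\sigma y-1/(1+\Lambda)\) by \(-\Lambda\). On \(\cM\) we have \(y\ge(1-\Lambda)/(1-\sigma)\). Hence, on \(\cS\cap\cM\),
\[
 G\le\frac{b\Lambda-1}{(1-\sigma)(1+\Lambda)}<0 .
\]
Consequently, on \(\cF(\cS\cap\cM)\) we have \(G>0\) and \(x>1/(1+\Lambda)\). A small subset of \(\cM\) therefore cannot be cut at two consecutive times. Since \(\cF\) is bi-Lipschitz, (A3) holds with \(K_n=2^{\lceil n/2\rceil}\).

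For (A4) we follow \cite{Mis80}. If an unstable segment is split into at most two parts in two steps, one of them is longer than the segment by a factor \(\lambda^2/2>1\). So eventually we find a piece that is cut by \(\cS\) and one of whose two images is cut again. That image joins \(\cF(\cS\cap\cM)\) to \(\cS\cap\cM\), so it crosses the half-line \(\{G=0,\ x>0\}\). This half-line is contracted to the fixed point. Later pieces thus converge to a short unstable segment \(W_*\) centered at the fixed point, uniformly for nearby initial segments. Compactness gives (A4).

In \eqref{eq:mobius}, each map is injective and the sign of its value determines the branch. Hence distinct words of equal length send \(\mathscr C^u\) to disjoint cones, and pull \(\mathscr C^s\) back to disjoint cones. Apply (A4) to two disjoint subsegments of \(W_*\). The resulting pieces have overlapping projections, so they belong to distinct words. This proves both parts of (N).

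The constants in our proofs depend on the family only through \(\cC^2\) bounds, (A1)--(A3), and finitely many pieces of the map at \(t_\circ\), which persist for nearby maps. So they are uniform over the lines parallel to the axes near a point of \(\mathcal U\). Fubini's theorem gives the \(W^{1,p}\) claim. A continuous \(W^{1,p}\) function of two variables with \(p>2\) is differentiable almost everywhere.
\end{proof}

\section{Coupling}\label{sec:coupling}

We prove Propositions \ref{prop:mixing} and \ref{prop:fourier} with a single cancellation argument. Fix a large time \(n\), put \(\ell=\lfloor\sqrt n\rfloor\), and let \(L\ge1\). We \emph{twist} the evolution of standard families. At step \(j<n\), the density of a segment of slope \(u\) in the cell \(\cO_i\) is also multiplied by a number \(\tau_j(i,u)\) of modulus one, which is \(L\)-Lipschitz in \(u\). This affects neither \(|\cG|\) nor \(\cZ(\cG)\).

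Fix an \(L\)-Lipschitz function \(\psi\) with \(|\psi|\le1\). For a family given at a time \(j\le n\), its \emph{value} is the integral of \(\psi\) against its twisted evolution at time \(n\). The value is at most \(|\cG|\) in modulus. By Lemma \ref{lem:match}, two \(\ve\)-close segments of density one have values that differ by at most \(CL\ve\).

Call \(\cG\) \emph{\(B\)-regular} if \(|\cG|\le B\) and \(\cZ(\cG)\le2C_1B\). Any family \(\cG\) is \(B\)-regular at all times for some \(B\asymp\cZ(\cG)\). Call a segment \emph{long} if its length is at least \(1/(16C_1)\). In a \(B\)-regular family, the other segments carry mass at most \(B/8\).

From now on, \(W_*\) is the segment given by (A4) at \(t_\circ\). A slightly shortened piece persists under small changes of the segment and of the parameter. By compactness, for a given \(\ve\) and after shrinking \(P\), there is one time at which every long segment has a piece \(\ve\)-close to \(W_*\), for all \(t\in P\). We use this for finitely many values of \(\ve\) only.

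A \emph{couple} consists of two pairs \((W,\rho)\), \((W',\rho')\) of a family, with both segments \(\ve\)-close to \(W_*\). To form couples, we may cut each segment into boundedly many parts, and split a density into summands with the same argument. Each pair belongs to at most one couple. A couple has \emph{angle} \(\vartheta\) if, on a set of measure at least \(c\) of points matched for \(\ell\) steps, the arguments of the two evolved densities differ by at least \(\vartheta\) modulo \(2\pi\).

\begin{lemma}\label{lem:cancel}
Let \(\cG\) be \(B\)-regular at a time \(j\le n-3\ell\). Suppose that either \(|\cG|\le B/2\), or after boundedly many steps the family contains couples of angle \(\vartheta\) with \(\sum\min\{|\rho|,|\rho'|\}\ge cB\). Then we can modify the family, changing its value by at most \(CL\lambda^{-\ell}B\), so that it is \((1-c\vartheta^2)B\)-regular at all times from \(j+3\ell\) on. The modification preserves \(\sum\rho|W|\).
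\end{lemma}
\begin{proof}
In the second case, evolve the couples for \(\ell\) steps. Move the density of each matched part of the image of \(W'\) onto the corresponding part of the image of \(W\), and add the two densities. These parts are \(C\lambda^{-\ell}\)-close and have total density at most \(CB\). This bounds the change of value, and the new family has \(\cZ\le CB\). If the arguments of \(\rho_1\) and \(\rho_2\) differ by at least \(\vartheta\), then
\[
 |\rho_1+\rho_2|\le|\rho_1|+|\rho_2|-c\vartheta^2\min\{|\rho_1|,|\rho_2|\}.
\]
So the mass is now at most \((1-c\vartheta^2)B\). In the first case this holds with no modification. We may assume \(c\vartheta^2\le1/2\), and Lemma \ref{lem:growth} restores regularity within \(\ell/2\) steps.
\end{proof}

If the lemma can be applied at \(r\) times that are at least \(3\ell\) apart, the value of \(\cG\) is at most
\begin{equation}\label{eq:iterate}
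 C\cZ(\cG)\bigl(e^{-c\vartheta^2r}+nL\lambda^{-\ell}\bigr).
\end{equation}

\begin{proof}[\textbf{Proof of Proposition \ref{prop:mixing}}]
Use no twist, and let \(\cG\) be real with \(\cG(1)=0\). If it is \(B\)-regular and \(|\cG|>B/2\), then the long segments of each sign carry mass at least \(B/8\). Their pieces near \(W_*\) form couples with opposite densities. For small fixed \(\ve\), these have angle \(\pi\), by Lemma \ref{lem:match}. By \eqref{eq:iterate},
\[
 |\cG(\vf\circ\cF^n)|\le C\cZ(\cG)e^{-c\sqrt n}\|\vf\|_{\rm Lip}.
\]
Let \(\cG_0\) be a segment of definite length and unit mass. Applying the estimate to \(\cF^j\cG_0-\cG_0\), we see that \(\cF^n\cG_0\) converges at this rate to a probability measure \(\mu_t\). By Lemma \ref{lem:growth}, \(\mu_t(\cS)=0\), so \(\mu_t\) is invariant. Finally, apply the estimate to \((W,1)-|W|\cG_0\).
\end{proof}

\subsection{Constant derivative}

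\begin{proof}[\textbf{Proof of Proposition \ref{prop:fourier} under (D)}]
Let \(X\le|\xi|\le2X\) with \(X\) large. Let \(n\asymp\log X\) be the least integer with \(|\sigma|^nX<X^{1/4}\). If \(k<n\), apply \eqref{eq:scaling} to the words of length \(k\) and integrate by parts. Each contributes at most \(C|\alpha_w|X^{-1/4}\), and Lemma \ref{lem:slices}(d) bounds the total by \(CX^{-c}\).

Let \(k\ge n\). The measure \(e^{\ii\xi\sigma^ny}h_{k-n}\,dm\) is a superposition of families of horizontal segments with bounded total \(\cZ\). With the twists \(\tau_j(i)=\exp(\ii\xi\sigma^{n-1-j}d_i)\), its value is \(\int e^{\ii\xi y}\psi\,h_k\,dm\).

The segment \(W_*\) is horizontal, being a limit of pieces of horizontal segments. Two disjoint subsegments of it have pieces \(\ve\)-close to \(W_*\), with words \(v,v'\) of equal length. By injectivity these pieces have different heights, so \(\Delta=d_v-d_{v'}\ne0\). This persists for nearby parameters and nearby segments. Hence every long segment, after first passing near \(W_*\), produces a couple in a fixed number of steps. If the couple is formed at time \(j\), its two arguments differ by \(\xi\sigma^{n-j}\Delta\), and they keep this difference along matched orbits. Write
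\[
 |\xi\sigma^{n-j}\Delta|=2\pi\zeta\beta^j,\qquad\beta=1/|\sigma|,\qquad\zeta\asymp X^{1/4}.
\]

We now use the Erd\H os--Kahane argument. Fix a small \(\vartheta>0\). Call \(t\) \emph{exceptional} if, for some \(\zeta\asymp X^{1/4}\), fewer than \(n^{3/4}\) of the numbers \(\zeta\beta^j\), \(0\le j\le n\), are at distance at least \(\vartheta\) from \(\bZ\). Write \(\zeta\beta^j=M_j+\epsilon_j\), where \(M_j\) is the nearest integer. Then
\[
 |M_{j+2}-M_{j+1}^2/M_j|\le C\max\{|\epsilon_j|,|\epsilon_{j+1}|,|\epsilon_{j+2}|\}.
\]
Given \(M_j\) and \(M_{j+1}\), there are thus at most \(C\) choices for \(M_{j+2}\), and at most one if the three errors are smaller than \(\vartheta\). So the exceptional parameters produce at most \(CX^{1/2}\exp(Cn^{3/4}\log n)\) sequences. Each sequence determines \(\beta=M_n/M_{n-1}+O(1/X)\). Since \(\sigma'\ne0\), the exceptional set has measure at most \(CX^{-1/3}\).

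For any other \(t\), Lemma \ref{lem:cancel} applies at \(cn^{1/4}\) times that are \(3\ell\) apart. Put \(\eta=\exp(-n^{1/5})\). For a segment \(V\) of the line \(x=sy+p\), take \(\psi=\psi_1((x-sy-p)/\eta)\,\psi_2(y)\). Here \(\psi_1\) is a bump function of integral one, and \(\psi_2\) smooths the indicator of the projection of \(V\) at scale \(\eta\). By Lemma \ref{lem:slices}(a),(c) and \eqref{eq:iterate} with \(L=C/\eta\),
\[
 \Bigl|\int_Vh_ke^{\ii\xi y}dy\Bigr|\le\frac1\eta\Bigl|\int e^{\ii\xi y}\psi\,h_k\,dm\Bigr|+C\eta^c\le C\exp(-cn^{1/5}).
\]
In the first inequality we used that \(Y_\omega\) does not change when the line is translated, because \(u_w=0\). Summing over dyadic \(X\) gives \eqref{eq:F}.
\end{proof}

\subsection{Non-constant directions}
Assume (N). Let \(W\subset\cM\) have slope \(u\), and let \(|s|\le\kappa_s\). For a point of \(W\) with itinerary \(w\) of length \(n\), let \(u_n\) be the slope of \(F_wW\), and set
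\[
 \Xi_n=\log\frac{|\det A_w|}{|\Lambda_w(u)|\,(1-su_n)} .
\]

\begin{lemma}\label{lem:spread}
There is \(c_3>0\) such that, for \(1\le L\le\exp(n^{c_3})\) and every interval \(I\) of length \(1/L\),
\[
 |\{z\in W:\ \Xi_n\in I\}|\le C|W|/L+C\exp(-cn^{1/4}).
\]
\end{lemma}
\begin{proof}
By Esseen's concentration inequality, the left side is at most \(\frac CL\int_{-L}^L|\int_We^{\ii\zeta\Xi_n}|\,d\zeta\). So it suffices to bound the inner integral by \(C\exp(-cn^{1/4})\) for \(1\le|\zeta|\le L\). This integral is the value of \((W,1)\) for \(\psi=1\) and the \(CL\)-Lipschitz twists \(|\det A_i/\Lambda_i(u)|^{\ii\zeta}\), where the last twist also includes the factor \((1-su_n)^{-\ii\zeta}\).

By the first part of (N), every long segment produces, in a fixed number of steps, a couple \(W_1,W_2\) whose slopes satisfy \(|u_1-u_2|\ge c(\ve)>0\). Let \(T=2+\log|\zeta|\). We claim that, for small fixed \(\ve\), this couple has angle \(T^{-C}\). The lemma then follows from \eqref{eq:iterate} with \(r\asymp\sqrt n\), if \(c_3\) is small.

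Along a word \(v\) of length \(\ell\), the two arguments differ by
\[
 \phi(s_v)=\phi_0+\zeta\log\frac{1-u_1s_v}{1-u_2s_v},\qquad|\phi'|\asymp|\zeta| .
\]
By \eqref{eq:concat}, for all words \(g,v,v'\),
\begin{equation}\label{eq:sdiff}
 |s_{gv}-s_{gv'}|\asymp|\alpha_g\sigma_g|\,|s_v-s_{v'}| .
\end{equation}
Stop the itinerary of each point of \(W_1\) at the first prefix \(g\) for which \(|\zeta\alpha_g\sigma_g|\) is below a small constant. Then \(|g|\le CT\) and \(|\zeta\alpha_g\sigma_g|\ge c\), and \(\phi\) varies by less than one over all continuations of \(g\). The stopped images of \((W_1,1)\) form a family with \(\cZ\le CT\). After \(C\log T\) more steps, at least half of its mass lies on long segments.

By (A4), the second part of (N) and \eqref{eq:sdiff}, each long segment contains two subsegments of length at least \(c\) with the following property. They lie in cylinders \(\cO_f,\cO_{f'}\) of bounded length, and \(|s_{fv}-s_{f'v'}|\ge c\) for all \(v,v'\). These constants do not depend on \(\ve\). The total time used is at most \(CT\le\ell\). By \eqref{eq:sdiff}, a value of \(\phi\) on one subsegment and a value on the other differ by an amount between \(2T^{-C}\) and \(1\). So on at least one of the two, \(\phi\) stays at distance \(T^{-C}\) from \(2\pi\bZ\).

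The corresponding points of \(W_1\) have measure bounded below independently of \(\ve\). The unmatched points have measure at most \(C\ve\). This proves the claim.
\end{proof}

\begin{proof}[\textbf{Proof of Proposition \ref{prop:fourier} under (N)}]
Let \(|\xi|\) be large, and put \(L=\exp((\log|\xi|)^{c_3/2})\). We show that \(|\int_Vh_ke^{\ii\xi y}dy|\le CL^{-c}\) for all \(t\), \(k\) and \(V\). Decompose the integral by \eqref{eq:scaling} over \(w\in\cW_{L/|\xi|}\). By Lemma \ref{lem:slices}(d), it suffices to prove
\begin{equation}\label{eq:goodword}
 \Bigl|\int_{V_w}h_{k-|w|}\,e^{\ii\xi_wy}dy\Bigr|\le CL^{-c}
\end{equation}
outside a set of words of \(\nu_{t,k,V}\)-measure \(O(L^{-c})\). If \(|w|=k\), integrate by parts. The other words have \(|\xi_w|\asymp L\) and length \(n\asymp\log|\xi|\). We can treat each \(n\) separately, since \(\log|\xi|=L^{o(1)}\).

Let \(v\) consist of the first \(\lceil C'\log L\rceil\) symbols of \(w\), with \(C'\) large. The line of \(V_w\) is \(C\lambda^{-|v|}\)-close to \(V^v=\{x=s_vy+p_v\}\). Cut a bounded part of \(V^v\), covering all heights of \(\cM\), into segments \(I\) of length \(L^{-\gamma/8}\). Set
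\[
 G_v(\zeta)=\sum_I\Bigl|\int_Ih_{k-n}\,e^{\ii\zeta y}dy\Bigr| .
\]
By Lemma \ref{lem:slices}(a),(c), the left side of \eqref{eq:goodword} is at most \(G_v(\xi_w)+CL^{-c}\).

For a finite positive measure \(\pi\) on \(\bR\), comparison with the Fej\'er kernel gives \(\int_{-CL}^{CL}|\widehat\pi|^2\le CL\,(\pi\times\pi)\{|y-y'|\le1/L\}\). For our slices this is \(O(L^{1-\gamma})\), by Lemma \ref{lem:slices}(a). Hence \(\int_{-CL}^{CL}G_v\le CL^{1-3\gamma/8}\). Since \(G_v\) is \(C\)-Lipschitz, the set \(\{|\zeta|\asymp L:\ G_v(\zeta)>L^{-\gamma/8}\}\) is covered by \(CL^{1-\gamma/8}\) unit intervals. Call \(w\) \emph{bad} if \(\xi_w\) lies in this set. It remains to bound the measure of the bad words.

The measure \(h_{k-n}\,dm\) is dominated by a superposition of positive families with bounded total \(\cZ\). Let \(W\) be one of their segments. On \(W\cap\cO_v\),
\[
 \log|\xi_w|=\Xi_n+\log|\xi|+\log(1-s_vu)+O(1/L).
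\]
So a bad itinerary confines \(\Xi_n\) to \(CL^{1-\gamma/8}\) intervals of length \(1/L\). There are at most \(L^C\) words \(v\). By Lemma \ref{lem:spread},
\[
 \sum_{w\text{ bad}}\int_{\cO_w}h_{k-n}\,dm\le CL^{-\gamma/8}+L^C\exp(-cn^{1/4})\le CL^{-\gamma/8}.
\]
Average over the horizontal translates of the line of \(V\) by at most \(\eta\), and use Lemma \ref{lem:slices}(c). We obtain
\[
 \sum_{w\text{ bad}}\nu_{t,k,V}[w]\le C\eta^{-1}L^{-\gamma/8}+C\eta^c .
\]
The choice \(\eta=L^{-\gamma/16}\) completes the proof.
\end{proof}

\end{document}
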